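\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\Bad{\mathbf{Bad}_{2\times2}}
\def\cD{\mathcal{D}}
\def\cC{\mathcal{C}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\fh{\mathfrak{h}}
\def\ft{\mathfrak{t}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Badly approximable matrices for a continuum of weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $i,j>0$ with $i+j=1$, let $\Bad(i,j)$ be the set of real $2\times2$ matrices that are badly approximable with weight $(i,j)$ on both the forms and the variables. Countable intersections of these sets are known to be nonempty. We show that the intersection over \emph{all} weights contains explicit matrices with four algebraically independent entries. They are lacunary series whose digits lie in a dihedral group, and the proof is a two-dimensional folding lemma. From these series we obtain a compact subset of $\Sp_4(\R)/\Sp_4(\Z)$, invariant under the full diagonal group, that meets no closed orbit of a proper subgroup containing the diagonal group. Its minimal sets and invariant measures are not homogeneous and have no rank one factor.
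\end{abstract}

\section{Introduction}\label{intro}
Fix weights
\begin{equation}\label{ij}
i,j\in(0,1),\;\;i+j=1,
\end{equation}
and for $v\in\R^2$ write $|v|_{i,j}=\max\{|v_1|^{1/i},|v_2|^{1/j}\}$.

\begin{defn}[Badly approximable matrices with weights $(i,j)$]
\[
\Bad(i,j)=\Big\{A\in\Mat_2(\R):\inf_{p,q\in\Z^2,\;q\neq0}|q|_{i,j}\,|Aq+p|_{i,j}>0\Big\}.
\]
\end{defn}

\noindent
Schmidt's conjecture asked whether two of the analogous sets of vectors intersect. Badziahin, Pollington and Velani \cite{BPV} proved it, and treated countably many weights that stay away from $(0,1)$ and $(1,0)$. Nesharim \cite{Nesharim} and An \cite{An} removed that restriction. For matrices, the following is a special case of a recent theorem of Wu \cite{Wu}.

\begin{thm}[Wu]\label{wu}
For any sequence $\{(i_t,j_t)\}_{t\in\N}$ satisfying (\ref{ij}),
\[
\dim\Big(\bigcap_{t\in\N}\Bad(i_t,j_t)\Big)=4.
\]
\end{thm}

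These results say nothing about uncountable families of weights, which is where the subject began: a counterexample to Littlewood's conjecture would be badly approximable for all weights at once. The common expectation is that a continuum of such conditions can hold only for an algebraic reason. For matrices such reasons exist. If $\alpha,\beta$ are badly approximable numbers then $\diag(\alpha,\beta)$ lies in every $\Bad(i,j)$, and a construction of Wang and Wei \cite{WW} corresponds to the multiples $\alpha M$ of suitable integer matrices $M$. In both cases the entries satisfy two rational linear relations. We construct matrices whose entries satisfy no algebraic relation at all.

\begin{defn}[Folded matrix]\label{folded}
Let $I$ be the identity matrix, and let
\[
J=\begin{pmatrix}1&1\\-2&-1\end{pmatrix},\qquad
K=\begin{pmatrix}1&1\\0&-1\end{pmatrix},\qquad
L=\begin{pmatrix}1&0\\-2&-1\end{pmatrix}.
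\]
We have $K^2=L^2=I$ and $LK=-KL=J$. Hence $\cD=\{\pm I,\pm J,\pm K,\pm L\}$ is a dihedral subgroup of $\GL_2(\Z)$, and $\cC=\{\pm I,\pm J\}$ is normal in $\cD$. Given an integer $b\geq2$, a \emph{folded matrix} is a sum
\begin{equation}\label{series}
A=\sum_{\ell=0}^\infty M_\ell\,b^{-2^\ell},\qquad M_\ell\in\cD.
\end{equation}
The matrices $M_\ell$ are its \emph{digits}.
\end{defn}

\begin{thm}\label{allWeights}
Let $A$ be a folded matrix and $c=(1000b)^{-2}$. Then for all $p,q\in\Z^2$ with $q\neq0$,
\begin{equation}\label{mainIneq}
\max_{k=1,2}\Big(\max\{1,|q_k|\}\cdot|(Aq+p)_k|\Big)\geq c.
\end{equation}
In particular,
\[
A\in\bigcap_{0<i<1}\Bad(i,1-i).
\]
If the digits are $I,J,K,L,I,J,K,L,\dots$, then the four entries of $A$ are algebraically independent over $\Q$.
\end{thm}

The expectation mentioned above has a precise dynamical form, and our second result concerns it. Let
\[
T=\{\diag(t_1,t_2,t_1^{-1},t_2^{-1}):t_1,t_2>0\}.
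\]
Let $G$ be $\SL_4(\R)$ or $\Sp_4(\R)$, the latter preserving the form $x\cdot y'-x'\cdot y$ on $\R^2\times\R^2$, and let $\Gamma=G\cap\SL_4(\Z)$. In $\Sp_4(\R)$, the group $T$ is the full positive diagonal group.

\begin{defn}[Special point]
A point $z\in G/\Gamma$ is \emph{special} if $Fz$ is closed for some closed subgroup $F$ with $T\subseteq F\subsetneq G$.
\end{defn}

\noindent
Margulis \cite[\S1]{Margulis} conjectured that orbit closures and ergodic measures of higher rank diagonal groups are homogeneous, unless they live on a closed orbit on which the action has an algebraic factor of rank one. For measures see also \cite{KS}, and for the case of positive entropy see \cite{EKL,EL}. Maucourant \cite{Maucourant}, Shapira \cite{Shapira} and Tomanov \cite{Tomanov} found counterexamples for orbit closures. Each of their orbits is unbounded or lies in a closed orbit of a proper subgroup. The closest result to ours is the following case of \cite[Theorem A]{WW}.

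\begin{thm}[Wang--Wei]\label{ww}
There is $z\in\Sp_4(\R)/\Sp_4(\Z)$ such that $Tz$ is bounded and $\overline{Tz}\setminus Tz$ is not covered by countably many orbits of proper closed subgroups.
\end{thm}

\noindent
Far from the wall $t_1=t_2$, the lattices in this orbit approach direct sums of planar lattices, up to finite index. Those limits are special. So Theorem~\ref{ww} leaves open whether every bounded orbit has a special point in its closure, which would reduce the study of compact minimal sets to smaller groups. We show that even this weak form of rigidity fails.

\begin{thm}\label{noSpecial}
Let $G$ be $\Sp_4(\R)$ or $\SL_4(\R)$. There is a nonempty compact $T$-invariant set $\Omega\subseteq G/\Gamma$ that contains no special point.
\end{thm}

\begin{cor}\label{measures}
For both groups, $G/\Gamma$ carries a compact $T$-minimal set $Y$ and a $T$-invariant ergodic probability measure $\mu$ with support $Y$, such that $Y$ contains no special point. Neither $Y$ nor $\mu$ is homogeneous, and neither lives on a closed orbit with a rank one factor.
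\end{cor}

The method needs the same weights on the forms and on the variables. It does not decide Littlewood's conjecture, nor whether a \emph{vector} can be badly approximable for uncountably many weights.

The one-dimensional model for the proof is the folding lemma for continued fractions \cite{MF,vdPS}, which explains why $\sum b^{-2^\ell}$ has bounded partial quotients \cite{Shallit}. Paperfolding first entered a Littlewood-type problem in the counterexample of Adiceam, Nesharim and Lunnon \cite{ANL} over function fields. Here we fold a square in $T$ along its two midlines. A fold along just one midline replaces a digit by its triangular factors, and $\cD$ is chosen so that these factors are again in $\cD$.

\vspace{6mm}
The paper is organized as follows. Section~\ref{mainTheorem} states the folding step, Theorem~\ref{fold}, and deduces Theorem~\ref{allWeights} from it. Section~\ref{conclusions} contains the proofs of Theorem~\ref{noSpecial} and Corollary~\ref{measures}. Theorem~\ref{fold} is proved in Section~\ref{mainKey}. Two standard arguments are given in the appendices.

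\section{Main Theorem}\label{mainTheorem}
Write vectors of $\R^4$ as pairs $(x,y)\in\R^2\times\R^2$. We use the maximum norm and its operator norm, and $\delta(\Lambda)$ is the least norm of a nonzero vector of a lattice $\Lambda$. For $s\in\R^2$ and $X\in\Mat_2(\R)$ let
\[
a_s=\begin{pmatrix}b^{s_1}&0\\0&b^{s_2}\end{pmatrix},\qquad
g_s=\begin{pmatrix}a_s&0\\0&a_{-s}\end{pmatrix},\qquad
u(X)=\begin{pmatrix}I&X\\0&I\end{pmatrix},
\]
\[
\Lambda(X)=u(X)\Z^4=\{(Xq+p,q):p,q\in\Z^2\}.
\]
Then $T=\{g_s:s\in\R^2\}$ and
\begin{equation}\label{conj}
g_s\,u(X)=u(a_sXa_s)\,g_s.
\end{equation}
Let $\cW$ be the finite group generated by the sign changes of the four coordinates and by the two exchanges $x_k\leftrightarrow y_k$. Its elements are isometries and normalize $T$. Let $w_0\in\cW$ be the map $(x,y)\mapsto(y,x)$.

Everything rests on the following identity.

\begin{thm}[Folding]\label{fold}
Let $N\in\N$, $B\in b^{-N}\Mat_2(\Z)$, $M\in\cD$ and $s\in\R^2$. For $k=1,2$ put
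\[
d_k=|s_k-N|,\qquad s_k'=N-d_k.
\]
Then there exist $\omega\in\cW$, $P,Q\in\cD$, and a matrix $X$ with diagonal entries $\pm1$ and off-diagonal entries of absolute value at most $2$, such that
\begin{equation}\label{foldEq}
g_s\Lambda(B+b^{-2N}M)=\omega\,u(a_{-d}Xa_{-d})\,g_{s'}\Lambda(PBQ).
\end{equation}
If $M\in\cC$ then $PQ\in\cC$. If $s_1,s_2>N$ then $\omega=w_0$.
\end{thm}

\noindent
In words, deleting the last digit folds the square $[0,2N]^2$ onto $[0,N]^2$. The remaining digits are permuted inside $\cD$, and the error decays exponentially with the distance from the creases.

To measure errors, put $\kappa(h)=1+\max\{\|h-1\|,\|h^{-1}-1\|\}$ for $h\in\SL_4(\R)$. This function is submultiplicative and invariant under conjugation by $\cW$. Each row of $a_{-d}Xa_{-d}$ has absolute sum at most $\max_kb^{-2d_k}+2b^{-d_1-d_2}$, so
\begin{equation}\label{oneStep}
\kappa\big(u(a_{-d}Xa_{-d})\big)\leq(1+2\cdot4^{-d_1})(1+2\cdot4^{-d_2}).
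\end{equation}
For $r\in\R$ define
\[
\rho_n(r)=\dist(r,2^{n+1}\Z)\;\;(n\geq0),\qquad
e_\ell(r)=\dist\big(r,2^{\ell-1}(2\Z+1)\big)\;\;(\ell\geq1).
\]
These functions satisfy
\begin{equation}\label{tent}
|\rho_\ell(r)-2^{\ell-1}|=e_\ell(r),\qquad 2^{\ell-1}-e_\ell(r)=\rho_{\ell-1}(r).
\end{equation}
For $s\in\R^2$ write $\rho_n(s)=(\rho_n(s_1),\rho_n(s_2))\in[0,2^n]^2$ and
\[
\Pi_n(s)=\prod_{k=1,2}\;\prod_{\ell>n}\big(1+2\cdot4^{-e_\ell(s_k)}\big).
\]
The sets $2^{\ell-1}(2\Z+1)$ are pairwise disjoint, so the numbers $e_\ell(s_k)$ are distances from $s_k$ to distinct integers. Considering separately the integers on either side of $s_k$, we see that if $e_\ell(s_k)\geq R$ for all $\ell>n$ and $k=1,2$, then
\begin{equation}\label{product}
\Pi_n(s)\leq\prod_{r=0}^\infty\big(1+2\cdot4^{-R-r}\big)^4.
\end{equation}
The right hand side tends to $1$ as $R\to\infty$. For $R=0$ it is at most $(3\cdot\frac32\cdot\frac98\cdot e^{1/24})^4<1000$.

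\begin{lem}\label{iterate}
Let $A$ be as in (\ref{series}) and $A_n=\sum_{\ell\leq n}M_\ell b^{-2^\ell}$. For every $s\in[0,\infty)^2$ and $n\geq0$ there exist $\omega\in\cW$, $P,Q\in\cD$ and $h\in\SL_4(\R)$ such that
\begin{equation}\label{iterateEq}
g_s\Lambda(A)=h\,\omega\,g_{\rho_n(s)}\Lambda(PA_nQ),\qquad\kappa(h)\leq\Pi_n(s).
\end{equation}
If all the digits are in $\cC$ then $PQ\in\cC$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{iterate} using Theorem~\ref{fold}]
Take $m>n$ with $2^m\geq\max\{s_1,s_2\}$. Then $\rho_m(s)=s$, and by (\ref{conj}),
\[
g_s\Lambda(A)=u\big(a_s(A-A_m)a_s\big)\,g_{\rho_m(s)}\Lambda(A_m).
\]
For any $P,Q\in\cD$ and $\ell\geq1$, Theorem~\ref{fold} applies to $g_{\rho_\ell(s)}\Lambda(PA_\ell Q)$ with
\[
N=2^{\ell-1},\qquad B=PA_{\ell-1}Q,\qquad M=PM_\ell Q.
\]
By (\ref{tent}) we then have $d_k=e_\ell(s_k)$ and $s'=\rho_{\ell-1}(s)$. Apply it for $\ell=m,\dots,n+1$, and move the elements of $\cW$ to the right of the unipotent factors by conjugation. By (\ref{oneStep}) we obtain the identity in (\ref{iterateEq}) with
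\[
\kappa(h)\leq\kappa\big(u(a_s(A-A_m)a_s)\big)\,\Pi_n(s).
\]
If the digits are in $\cC$, the condition $PQ\in\cC$ is kept at each step, because $\cC$ is normal in $\cD$. Finally let $m\to\infty$ along a subsequence on which $\omega,P,Q$ are constant and $h$ converges.
\end{proof}

\begin{proof}[Deduction of Theorem~\ref{allWeights} from Lemma~\ref{iterate}]
If $s\in[0,1]^2$ then $\delta(g_s\Lambda(X))\geq1/b$ for every $X$, as one sees by treating $q\neq0$ and $q=0$ separately. Lemma~\ref{iterate} with $n=0$ and (\ref{product}) therefore give
\begin{equation}\label{systole}
\delta(g_s\Lambda(A))\geq\delta_0:=\frac1{1000b}\qquad\text{for all }s\in[0,\infty)^2.
\end{equation}
Suppose that (\ref{mainIneq}) fails for some $p$ and $q\neq0$, and put $x=Aq+p$. Define $s\in[0,\infty)^2$ by $b^{s_k}=\lambda\max\{1,|q_k|\}/\delta_0$, with $\lambda>1$. If $\lambda$ is close enough to $1$, all coordinates of $g_s(x,q)$ are smaller than $\delta_0$ in absolute value. This contradicts (\ref{systole}) and proves (\ref{mainIneq}).

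Now let $(i,j)$ be as in (\ref{ij}) and $H=|q|_{i,j}\geq1$. By (\ref{mainIneq}), either $|x_1|\geq cH^{-i}$ or $|x_2|\geq cH^{-j}$. Hence $H|x|_{i,j}\geq\min\{c^{1/i},c^{1/j}\}$, and $A\in\Bad(i,j)$. The last assertion of the theorem is the first part of the next lemma.
\end{proof}

\begin{lem}\label{independent}
\begin{enumerate}
\item The folded matrix with digits $I,J,K,L,I,J,K,L,\dots$ has algebraically independent entries.
\item The folded matrix with digits $I,J,I,J,\dots$ equals $\alpha I+\beta J$, with $\alpha,\beta$ algebraically independent.
\end{enumerate}
\end{lem}

\noindent
This is an application of Mahler's method, given in \ref{appMahler}.

\section{Conclusions}\label{conclusions}
We identify $G/\Gamma$ with the closed set of lattices $G\Z^4$. For $X\in\Mat_2(\R)$ let $\Omega(X)$ be the set of all limits of lattices $g_s\Lambda(X)$ along sequences with $\min\{s_1,s_2\}\to\infty$. It is closed and $T$-invariant. If $A$ is folded, then $\Omega(A)$ is compact and nonempty by (\ref{systole}) and Mahler's compactness criterion.

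The main point is that $A$ is not forgotten in the limit. It reappears in the closure of every orbit in $\Omega(A)$, at the places where two long creases cross.

\begin{lem}\label{centre}
Let $A$ be folded and $z\in\Omega(A)$. Then $\overline{Tz}$ contains a lattice
\begin{equation}\label{centreEq}
z_*=\omega\,u(M)\,w_0\,\Lambda(PAQ),\qquad\omega\in\cW,\;\;M,P,Q\in\cD.
\end{equation}
If all the digits of $A$ are in $\cC$, then $M\in\cC$ and $PQ\in\cC$.
\end{lem}

\begin{proof}
Write $z=\lim_rg_{s(r)}\Lambda(A)$, where both coordinates of $s(r)$ tend to infinity. Fix $n\geq2$, put $N=2^{n-1}$, and let $t(r)$ be a point of $(N(2\Z+1))^2$ nearest to $s(r)$. Along a subsequence $t(r)-s(r)$ converges, and then $g_{t(r)}\Lambda(A)$ converges to a point $z_n\in Tz$.

We have $\rho_n(t(r))=(N,N)$, and $e_\ell(t(r)_k)\geq N$ for all $\ell>n$. Apply Lemma~\ref{iterate} and (\ref{product}), and pass to a further subsequence in $r$. This gives
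\[
z_n=h_n\,\omega_n\,g_{(N,N)}\Lambda(P_nA_nQ_n),
\]
where $\kappa(h_n)\to1$ as $n\to\infty$. By (\ref{conj}),
\[
g_{(N,N)}\Lambda(P_nA_nQ_n)=u(P_nM_nQ_n)\,g_{(N,N)}\Lambda(P_nA_{n-1}Q_n).
\]
Use Theorem~\ref{fold} once more, with $N/2$ in place of $N$ and with $s=(N,N)$. Here $s'=0$ and $\omega=w_0$, so
\[
z_n=h_n\,\omega_n\,u(P_nM_nQ_n)\,w_0\,u(b^{-N}X_n)\,\Lambda(P_n'A_{n-2}Q_n'),
\]
with $X_n$ bounded and $P_n',Q_n'\in\cD$. If the digits are in $\cC$, then so are $P_nM_nQ_n$ and $P_n'Q_n'$. Let $n\to\infty$ along a subsequence on which all the elements of $\cW$ and $\cD$ in this formula are constant.
\end{proof}

Let $\ft$ be the Lie algebra of $T$. For a lattice $z\subseteq\R^4$, call a subspace of $\Mat_4(\R)$ \emph{$z$-rational} if it is spanned by matrices that map $\Q z$ into itself. Let $\fh(z)$ be the smallest $z$-rational Lie subalgebra containing $\ft$.

\begin{lem}\label{large}
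Let $z_*$ be the lattice given by Lemma~\ref{centre}. If $A$ is the first matrix of Lemma~\ref{independent}, then $\dim\fh(z_*)\geq15$. If it is the second, then $\dim\fh(z_*)\geq10$.
\end{lem}

\begin{proof}
Since $\cW$ normalizes $\ft$, we may assume that $\omega$ is the identity. Let $\cV=\Mat_2(\R)$ in the first case and $\cV=\R I+\R J$ in the second. The maps $X\mapsto PXQ$ and $X\mapsto MXM$ are rational automorphisms of $\cV$. So $B=PAQ$ lies in $\cV$, and its coordinates in a rational basis of $\cV$ are algebraically independent. Put $\gamma=u(M)w_0\in\GL_4(\Z)$ and
\[
\nu(X)=\gamma\begin{pmatrix}0&X\\0&0\end{pmatrix}\gamma^{-1}
=\begin{pmatrix}MX&-MXM\\X&-XM\end{pmatrix}.
\]
Then $\nu(X)\nu(X')=0$ for all $X,X'$, and $z_*=(1+\nu(B))\Z^4$.

Write $\fh=\fh(z_*)$. The space $\fh_0=(1-\nu(B))\,\fh\,(1+\nu(B))$ is spanned by rational matrices. For a rational matrix $Z\in\ft$, the map
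\[
\cV\to\Mat_4(\R)/\fh_0,\qquad X\mapsto(1-\nu(X))\,Z\,(1+\nu(X)),
\]
is polynomial with rational coefficients and vanishes at $B$. Hence it vanishes identically. Evaluating it at $B+\tau X$ gives $(1-\tau\nu(X))Z(1+\tau\nu(X))\in\fh$ for all real $\tau$. Therefore
\begin{equation}\label{bracket}
[Z,\nu(X)]\in\fh\qquad\text{for all }Z\in\ft,\;X\in\cV.
\end{equation}

As $\ft\subseteq\fh$, the algebra $\fh$ is a sum of weight spaces for $\ft$. By (\ref{bracket}) it contains every component of $\nu(X)$ of nonzero weight. For $Z=\diag(s_1,s_2,-s_1,-s_2)$, the weights in the upper right block are $2s_1$ and $2s_2$ on its diagonal, and $s_1+s_2$ off its diagonal. The lower left block has the opposite weights, and the other two blocks have weights $0$ and $\pm(s_1-s_2)$. Since $I\in\cV$ and $M\cV M=\cV$, it follows that
\[
\begin{pmatrix}0&X\\0&0\end{pmatrix},\;\begin{pmatrix}0&0\\X&0\end{pmatrix}\in\fh
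\qquad\text{for all }X\in\cV+\{\text{diagonal matrices}\}.
\]
In the first case these matrices generate $\mathfrak{sl}_4(\R)$. In the second case they give the six weights $\pm2s_1,\pm2s_2,\pm(s_1+s_2)$. Let $J_0$ be the off-diagonal part of $J$, and let $E$ be $\diag(1,0)$ or $\diag(0,1)$. Then
\[
\left[\begin{pmatrix}0&J_0\\0&0\end{pmatrix},\begin{pmatrix}0&0\\E&0\end{pmatrix}\right]
=\begin{pmatrix}J_0E&0\\0&-EJ_0\end{pmatrix}\neq0,
\]
which gives the two weights $\pm(s_1-s_2)$. Together with $\ft$ this makes dimension at least $10$.
\end{proof}

\noindent
We also need the following standard fact, proved in \ref{appClosed}.

\begin{lem}\label{closed}
If $z\in G/\Gamma$ is special and $Tz$ is bounded, then $\dim\fh(z)<\dim G$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{noSpecial}]
If $z$ is special, then so is every point of $\overline{Tz}$. By Lemma~\ref{closed}, it is enough to find a nonempty compact invariant set in which every orbit closure contains a point with $\dim\fh\geq\dim G$.

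For $G=\SL_4(\R)$, take $\Omega=\Omega(A)$ with the first matrix of Lemma~\ref{independent}, and apply Lemmas~\ref{centre} and~\ref{large}.

For $G=\Sp_4(\R)$, let $A=\alpha I+\beta J$ be the second matrix, and let $\Phi=\diag(2,-1)$. The matrix
\[
\Phi A=\begin{pmatrix}2\alpha+2\beta&2\beta\\2\beta&\beta-\alpha\end{pmatrix}
\]
is symmetric, so $u(\Phi A)\in G$ and $\Omega=\Omega(\Phi A)\subseteq G/\Gamma$. The map $\phi(x,y)=(\Phi x,y)$ commutes with $T$. Say that a lattice $z$ is \emph{linked} to a lattice $z'$ if $2z\subseteq\phi z'\subseteq z$. This relation is closed and $T$-invariant, and $\Lambda(\Phi A)$ is linked to $\Lambda(A)$. By (\ref{systole}), $\delta(g_s\Lambda(\Phi A))\geq\delta_0/2$ for $s\in[0,\infty)^2$. So $\Omega$ is compact and nonempty.

Let $z\in\Omega$. By compactness, $z$ is linked to some $z'\in\Omega(A)$. Let $z_*\in\overline{Tz'}$ be given by Lemma~\ref{centre}. By compactness again, some $z''\in\overline{Tz}$ is linked to $z_*$. Then $\Q z''=\phi\,\Q z_*$, so $\fh(z'')=\phi\,\fh(z_*)\,\phi^{-1}$. By Lemma~\ref{large} its dimension is at least $10=\dim G$.
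\end{proof}

\begin{proof}[Proof of Corollary~\ref{measures}]
Let $Y\subseteq\Omega$ be a minimal set. As $T$ is abelian, $Y$ carries an ergodic invariant probability measure $\mu$, whose support is $Y$ by minimality. If $Y$ or $\mu$ were homogeneous, $Y$ would be a single orbit of its stabilizer, a closed subgroup containing $T$. Since no point of $Y$ is special, this stabilizer would be $G$. But $G/\Gamma$ is not compact.

A rank one factor requires a closed subgroup $F\supseteq T$ with a closed orbit containing $Y$, and a continuous epimorphism of $F$ onto a Lie group under which $T$ has one-dimensional image. Again $F=G$. As $G$ is simple, the image of $T$ has dimension $0$ or $2$.
\end{proof}

\section{Proof Of Theorem \ref{fold}}\label{mainKey}
Put $\sigma=s-(N,N)$. By (\ref{conj}),
\begin{equation}\label{start}
g_s\Lambda(B+b^{-2N}M)=g_\sigma\,u(M)\,g_{(N,N)}\Lambda(B).
\end{equation}
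We shall factor $u(M)$ in a way that suits the quadrant of $\sigma$. The first proposition lists the factors that the lattice on the right can absorb.

\begin{prop}\label{absorb}
For $S\in\Mat_2(\Z)$ and $P,Q\in\GL_2(\Z)$,
\[
\begin{pmatrix}P&0\\0&Q^{-1}\end{pmatrix}\begin{pmatrix}I&0\\S&I\end{pmatrix}g_{(N,N)}\Lambda(B)=g_{(N,N)}\Lambda(PBQ).
\]
\end{prop}

\begin{proof}
The matrix $B'=b^NB$ is integral, and
\[
g_{(N,N)}\Lambda(B)=\{(x,b^{-N}q):x,q\in\Z^2,\;x\equiv B'q\bmod b^N\}.
\]
The lower triangular factor replaces $q$ by $q+b^NSx$, so it preserves this lattice. The block diagonal factor replaces $B'$ by $PB'Q$.
\end{proof}

Let $E$ be the diagonal matrix whose $k$'th entry is $1$ if $\sigma_k>0$ and $0$ otherwise, and put $E'=I-E$. Define
\[
w=\begin{pmatrix}E'&E\\E&E'\end{pmatrix}\in\cW,\qquad U=E'+EM,\qquad V=E'-ME.
\]
Then $w$ is an involution and $g_\sigma=w\,g_{-d}\,w$. The next proposition is the reason for our choice of digits.

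\begin{prop}\label{gauss}
There exist $P,Q\in\cD$ and diagonal sign matrices $\epsilon,\epsilon'$ such that
\[
U=\epsilon\,Q^{-1},\qquad V=P^{-1}\epsilon'.
\]
If $M\in\cC$ then $PQ\in\cC$. If $E=I$ then $\epsilon=\epsilon'=I$.
\end{prop}

\begin{proof}
For $E=0$ take $P=Q=I$. For $E=I$ take $P=-M^{-1}$ and $Q=M^{-1}$. Otherwise write $M=(m_{kl})$, so that
\[
E=\diag(1,0):\qquad U=\begin{pmatrix}m_{11}&m_{12}\\0&1\end{pmatrix},\quad V=\begin{pmatrix}-m_{11}&0\\-m_{21}&1\end{pmatrix},
\]
\[
E=\diag(0,1):\qquad U=\begin{pmatrix}1&0\\m_{21}&m_{22}\end{pmatrix},\quad V=\begin{pmatrix}1&-m_{12}\\0&-m_{22}\end{pmatrix}.
\]
Choose $(P,Q)$ from the following table.
\[
\begin{array}{c|cccc}
 &M=\pm I&M=\pm J&M=\pm K&M=\pm L\\\hline
E=\diag(1,0)&(I,I)&(L,K)&(I,K)&(L,I)\\
E=\diag(0,1)&(I,I)&(K,L)&(K,I)&(I,L)
\end{array}
\]
In each case the rows of $U$ are those of $Q=Q^{-1}$ up to sign, and the columns of $V$ are those of $P=P^{-1}$ up to sign. For $M\in\cC$ the table gives $PQ\in\{I,\pm J\}$.
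\end{proof}

\begin{proof}[Proof of Theorem~\ref{fold}]
By Proposition~\ref{gauss}, $U,V\in\GL_2(\Z)$. Put $X_0=(E+E'M)U^{-1}$. We claim that
\begin{equation}\label{ldu}
w\,u(M)=\begin{pmatrix}E'&E+E'M\\E&U\end{pmatrix}
=u(X_0)\begin{pmatrix}V^{-1}&0\\0&U\end{pmatrix}\begin{pmatrix}I&0\\U^{-1}E&I\end{pmatrix}.
\end{equation}
Multiplying out, only the upper left block needs checking, that is, $(E'-X_0E)V=I$. Since $EV=-EME=-UE$,
\[
(E'-X_0E)V=E'V+X_0UE=(E'-E'ME)+(E+E'ME)=I.
\]

For $E=0$, $I$, $\diag(1,0)$ and $\diag(0,1)$, the matrix $X_0$ is respectively
\[
M,\qquad M^{-1},\qquad
\frac1{m_{11}}\begin{pmatrix}1&-m_{12}\\m_{21}&\det M\end{pmatrix},\qquad
\frac1{m_{22}}\begin{pmatrix}\det M&m_{12}\\-m_{21}&1\end{pmatrix}.
\]
Every element of $\cD$ has determinant $\pm1$, diagonal entries $\pm1$, and off-diagonal entries of absolute value at most $2$. So $X=\epsilon'X_0\epsilon$ has the form required in the theorem.

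Let $\eta=\diag(\epsilon',\epsilon)\in\cW$. It commutes with $T$, and
\[
u(X_0)\,\diag(V^{-1},U)=\eta\,u(X)\,\diag(P,Q^{-1}).
\]
Combining (\ref{start}), (\ref{ldu}) and Proposition~\ref{absorb}, we get
\begin{align*}
g_s\Lambda(B+b^{-2N}M)
&=w\,g_{-d}\,w\,u(M)\,g_{(N,N)}\Lambda(B)\\
&=w\,\eta\,g_{-d}\,u(X)\,g_{(N,N)}\Lambda(PBQ)\\
&=w\,\eta\,u(a_{-d}Xa_{-d})\,g_{s'}\Lambda(PBQ).
\end{align*}
This is (\ref{foldEq}) with $\omega=w\eta$. If $s_1,s_2>N$ then $E=I$, and so $\omega=w_0$.
\end{proof}

\appendix
\gdef\thesection{Appendix \Alph{section}}

\section{Bounded Orbits Of Special Points}\label{appClosed}
\begin{proof}[Proof of Lemma~\ref{closed}]
Let $F$ be a closed subgroup with $T\subseteq F\subsetneq G$ and $Fz$ closed. Let $\Delta$ be the stabilizer of $z$ in $F$, and let $H\subseteq G$ be the Zariski closure of $\Delta$. We use the rational structure given by $z$. Then $\Delta$ consists of integer points, so $H$ is defined over $\Q$ and its Lie algebra is $z$-rational.

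We first show that $T\subseteq H$. By Chevalley's theorem \cite[Theorem 5.1]{Borel}, there are a representation $\pi$ of $\SL_4$ over $\Q$ and a rational vector $v\neq0$ such that $H$ is the stabilizer of the line $\R v$. The group $\pi(\Delta)$ preserves a rational lattice, so $\pi(\Delta)v\subseteq\{\pm v\}$. Since $Fz$ is closed, the orbit map $F/\Delta\to Fz$ is a homeomorphism. Since $Tz$ is bounded, $T\subseteq F_0\Delta$ for some compact $F_0\subseteq F$. Hence $\pi(T)v$ is bounded. The operators $\pi(g_s)$ are simultaneously diagonalizable, with eigenvalues $b^{\chi(s)}$ for linear forms $\chi$. So $v$ is fixed by $T$, and $T\subseteq H$.

It follows that $\dim\fh(z)\leq\dim H$. If $\dim H=\dim G$, then $H=G$, as $G$ is connected. The Lie algebra of $F$ is normalized by $\Delta$, so it would then be a nonzero ideal of the simple Lie algebra of $G$. This contradicts $F\neq G$.
\end{proof}

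\section{Algebraic Independence}\label{appMahler}
We use the following classical result of Mahler's method, see \cite{LvdP} and \cite[Chapters 3 and 4]{Nishioka}.

\begin{prop}\label{mahler}
Let $d\geq2$ be an integer, and let $f_1,\dots,f_m\in\Q[[\zeta]]$ converge in the unit disc and satisfy $f_r(\zeta^d)-f_r(\zeta)\in\Q[\zeta]$. Assume that no nontrivial complex linear combination of the $f_r$ is a rational function. Then $f_1(\xi),\dots,f_m(\xi)$ are algebraically independent for every algebraic $\xi$ with $0<|\xi|<1$.
\end{prop}

\begin{proof}[Proof of Lemma~\ref{independent}]
For $m\in\{2,4\}$ and $0\leq r<m$ let
\[
f_r(\zeta)=\sum_{\ell\geq0,\;\ell\equiv r\bmod m}\zeta^{2^\ell}.
\]
Then $f_r(\zeta^{2^m})-f_r(\zeta)=-\zeta^{2^r}$. A nontrivial linear combination of these series has infinitely many nonzero coefficients, separated by unbounded gaps, so it is not rational. By Proposition~\ref{mahler}, the $m$ numbers $\alpha_r=f_r(1/b)$ are algebraically independent.

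For $m=2$ this is the second assertion. For $m=4$ the matrix in question is
\[
\alpha_0I+\alpha_1J+\alpha_2K+\alpha_3L=
\begin{pmatrix}\alpha_0+\alpha_1+\alpha_2+\alpha_3&\alpha_1+\alpha_2\\-2\alpha_1-2\alpha_3&\alpha_0-\alpha_1-\alpha_2-\alpha_3\end{pmatrix},
\]
and the first assertion follows because $I,J,K,L$ is a basis of $\Mat_2(\Q)$.
\end{proof}

\noindent
Proposition~\ref{mahler} serves only to make the examples explicit. If the signs of the digits are allowed to vary, each $\alpha_r$ ranges independently over an uncountable set, and algebraically independent values can be chosen one at a time.

\end{document}
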